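\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\DF}{DF}

\begin{document}

\title[Winding and the Diederich-Forn{\ae}ss Index]{Winding, the Diederich-Forn{\ae}ss Index, and the Bergman Projection on Hartogs Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32U10, 32T27, 32A25}

\begin{abstract}
We show that every smooth bounded pseudoconvex Hartogs domain in $\C^2$ has Diederich-Forn{\ae}ss Index $\pi/(\pi+\Theta)$, where $\Theta$ is the largest angle through which the normal turns across an annulus in the boundary. The Bergman Projection of such a domain is bounded on $W^s$ exactly when $s<\pi/\Theta$, and Condition $R$ holds exactly when the index is one. We also obtain explicit Sobolev estimates on arbitrary smooth bounded pseudoconvex domains in $\C^2$, and show that these admit a Stein neighborhood basis whenever the index exceeds $2/3$.
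\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\Omega\subset\C^2$ is a bounded pseudoconvex domain with smooth boundary. Its Diederich-Forn{\ae}ss Index $\DF(\Omega)$ is the supremum of those $0<\tau<1$ for which some smooth defining function $\rho$ makes $-(-\rho)^\tau$ plurisubharmonic on $\Omega$. Diederich and Forn{\ae}ss proved that the index is positive \cite{DFb}, and that it can be arbitrarily small on their worm domains \cite{DFa}. The exterior counterpart is Yum's Steinness Index $S(\Omega)$ \cite{Yum1}, the infimum of those $\tau>1$ for which some $\rho^\tau$ is plurisubharmonic outside $\overline\Omega$ near $b\Omega$. If $S(\Omega)<\infty$, sublevel sets of $\rho$ form a Stein neighborhood basis for $\overline\Omega$. Liu \cite{Liu}, Yum \cite{Yum1,Yum2}, and Adachi and Yum \cite{AY} characterized both indices by differential inequalities at the weakly pseudoconvex points. Dall'Ara and Mongodi \cite{DM} reduced the inequality for $\DF$ to the Levi core. On worm domains the inequalities were solved in \cite{Liu} and \cite{Yum1}.

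The index is closely tied to the Bergman Projection $P$. Berndtsson and Charpentier \cite{BC} showed that $P$ is bounded on the Sobolev space $W^s(\Omega)$ for $0\le s<\DF(\Omega)/2$. Following Kohn \cite{Koh}, Liu and Straube \cite{LS} showed that in $\C^2$ index one gives boundedness for all $s\ge0$, and hence Condition $R$, which says that $P$ preserves $C^\infty(\overline\Omega)$. On worm domains, Barrett \cite{Bar} proved that boundedness fails beyond an explicit threshold, and Christ \cite{Chr} proved that Condition $R$ fails.

We call $\Omega$ Hartogs if it is invariant under the rotations $(z,w)\mapsto(e^{it}z,w)$. Suppose that such a domain has an annulus $M=\{A\le|z|^2\le B,\ w=w_0\}$ in its boundary, with $0<A<B$. We will see that the inner normal on $M$ is $(0,e^{i\theta})$ with $\theta=c\log|z|^2+\theta_0$ for real constants $c,\theta_0$. We define the \emph{winding} by
\[
 \Theta(M)=|c|\log\frac BA,\qquad \Theta=\sup_M\Theta(M),
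\]
with $\Theta=0$ if there is no such annulus. The signed distance function satisfies $|\tilde\delta_{w\bar z}|=C/|z|$ on $M$ with $C=|c|/2$, so that $\Theta(M)=2C\log\frac BA$.

Abdulsahib and Harrington \cite[Theorem 1.1]{AH} proved, in this notation, that $\DF(\Omega)\le\pi/(\pi+\Theta(M))$. They also gave a lower bound \cite[Theorem 1.3]{AH} under a regularity hypothesis. This requires, among other things, that the weakly pseudoconvex points with $\rho_z=0$ have finitely many components and be separated from the other weakly pseudoconvex points. Our main result computes the index with no hypothesis on these points.

\begin{thm}\label{main}
If $\Omega$ is Hartogs, then $\Theta$ is finite, it is attained by an annulus if it is positive, and
\[
 \DF(\Omega)=\frac{\pi}{\pi+\Theta},\qquad
 S(\Omega)=\begin{cases}\dfrac{\pi}{\pi-\Theta},&\Theta<\pi,\\[1ex] \infty,&\Theta\ge\pi.\end{cases}
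\]
\end{thm}

The same number determines the Sobolev regularity of $P$. We read $\pi/0$ as $\infty$.

\begin{thm}\label{sobolev}
Let $\Omega$ be Hartogs and $s\ge0$. Then $P$ is bounded on $W^s(\Omega)$ if and only if
\[
 s<\frac\pi\Theta=\frac{\DF(\Omega)}{1-\DF(\Omega)}.
\]
If $s>\pi/\Theta$, there is even a $\varphi\in C^\infty_c(\Omega)$ with $P\varphi\notin W^s(\Omega)$.
\end{thm}

In particular, Barrett's threshold is sharp.

\begin{cor}
On the worm domain with annulus $\{1\le|z|\le r,\ w=0\}$, for which $\Theta=\log r^2$, the Bergman Projection is bounded on $W^s$, $s\geq0$, if and only if $s<\pi/\log r^2$.
\end{cor}

Here necessity is the theorem of \cite{Bar}, while \cite{BC} and \cite{Liu} give sufficiency of $s<\pi/(2\pi+2\log r^2)$. Boas and Straube \cite{BS92} call a Hartogs domain with $\Theta=0$ nowhere wormlike, and they proved Condition $R$ for such domains. Theorems \ref{main} and \ref{sobolev} give the converse, which contains Christ's theorem.

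\begin{cor}\label{equiv}
For a Hartogs domain, the conditions $\Theta=0$, $\DF(\Omega)=1$, $S(\Omega)=1$, and Condition $R$ are equivalent.
\end{cor}

Under hypotheses on the weakly pseudoconvex points, index one is also equivalent to the existence of a family of good vector fields \cite[Theorem 1.6]{AH}. This condition, recalled in Section \ref{sec:good}, cannot be added to Corollary \ref{equiv}.

\begin{thm}\label{good}
There is a Hartogs domain with $\DF(\Omega)=1$ that admits no family of good vector fields.
\end{thm}

The next statement was known when the weakly pseudoconvex points form a single annulus, by work of Bedford and Forn{\ae}ss \cite{BF} (see \cite[Theorem 1.7]{AH}).

\begin{cor}\label{stein}
The closure of a Hartogs domain has a Stein neighborhood basis if $\Theta<\pi$, and has none if $\Theta>\pi$.
\end{cor}

Finally, part of the theory needs no symmetry.

\begin{thm}\label{general}
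Let $\Omega\subset\C^2$ be any smooth bounded pseudoconvex domain, and set $\tau=\DF(\Omega)$ and $k=\tau/(1-\tau)\in(0,\infty]$.
\begin{enumerate}
\item $P$ is bounded on $W^s(\Omega)$ for $0\le s<\max\{k/2,\ k-1/2\}$.
\item If $S(\Omega)<\infty$, then $\tau>1/2$ and $S(\Omega)\ge\tau/(2\tau-1)$.
\item If $\tau>2/3$, then $S(\Omega)\le(2\tau-1)/(3\tau-2)$, so $\overline\Omega$ has a Stein neighborhood basis.
\end{enumerate}
In particular, $\DF(\Omega)=1$ if and only if $S(\Omega)=1$.
\end{thm}

The case $\tau=1$ of (1) is due to \cite{LS}. By Theorem \ref{sobolev}, the range in (1) cannot be extended by more than $1/2$, and by Theorem \ref{main}, (2) is sharp. Part (3) removes both the symmetry and the annulus hypothesis from \cite[Corollary 1.8]{AH}. We do not decide whether (1) and (3) are optimal, or whether Condition $R$ forces index one without symmetry.

\section{Preliminaries}

\subsection{Notation and Definitions}

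Write $(z_1,z_2)=(z,w)$ and $H_g(X,Y)=\sum g_{z_j\bar z_k}X^j\overline{Y^k}$, and let $\nabla$ denote componentwise differentiation. Given a smooth defining function $\rho$, define near $b\Omega$
\[
 L=\rho_w\partial_z-\rho_z\partial_w,\quad
 N=\frac{\rho_{\bar z}\partial_z+\rho_{\bar w}\partial_w}{|L|^2},\quad
 \lambda=H_\rho(L,L),\quad a=H_\rho(L,N),
\]
where $|L|^2=|\rho_z|^2+|\rho_w|^2$. Then $L$ is divergence free and orthogonal to $N$, $L\rho=0$, and $N\rho=1$. The function $a$ is D'Angelo's one-form evaluated on $L$. Let $K=b\Omega\cap\{\lambda=0\}$. Since $\lambda\ge0$ on $b\Omega$, the first tangential derivatives of $\lambda$ vanish on $K$. Differentiating $L\rho=0$, and computing the inner product of $\nabla_{\bar L}L$ with $L$, we find
\begin{equation}\label{frame}
 \nabla_{\bar L}L=\bar aL-\lambda N,\qquad \partial\rho(\nabla_{\bar N}L)=-a.
\end{equation}
For a complex function $\beta$, a real function $\phi$, and $\kappa\in\R$, set
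\begin{gather*}
 D\beta=(\bar L-\bar a)\beta,\qquad \cR(\beta)=\re D\beta+|\beta|^2,\\
 \cL_\kappa\phi=\re\,(\bar L+(\kappa-1)\bar a)(L+\kappa a)\phi.
\end{gather*}
Then $\cL_\kappa e^g=e^g\cR(\kappa a+Lg)$ for real $g$, and \eqref{frame} gives
\begin{equation}\label{onK}
 \cL_\kappa\phi=H_\phi(L,L)+2\kappa\re(\bar aL\phi)+\cR(\kappa a)\phi\quad\text{on }K.
\end{equation}
If primes refer to the defining function $e^h\rho$, then on $b\Omega$
\begin{equation}\label{change}
 L'=e^hL,\qquad a'=e^h(a+Lh),\qquad \cR'(e^h\beta)=e^{2h}\cR(\beta).
\end{equation}

The first assertion below is the closedness of D'Angelo's form, due to Boas and Straube \cite{BS93}.

\begin{lem}\label{closed}
On $K$, $Da$ is real and $d\lambda=(Da-|a|^2)\,d\rho$.
\end{lem}
\begin{proof}
The third derivatives of $\rho$ cancel in
\[
 \bar N\lambda-\bar La=H_\rho(\nabla_{\bar N}L,L)-H_\rho(\nabla_{\bar L}L,N)+H_\rho(L,[N,L]).
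\]
As $[N,L]$ is a multiple of $L$, \eqref{frame} shows that the right side equals $-2|a|^2$ on $K$. So $\bar N\lambda=Da-|a|^2$ on $K$, where $d\lambda$ is a real multiple of $d\rho$.
\end{proof}

\subsection{An Interval of Exponents}

Let $I$ be the set of $\kappa\in\R$ such that $\cL_\kappa\phi<0$ on $K$ for some smooth $\phi>0$. It is open, it is independent of $\rho$ by \eqref{change}, and it is convex because $\cR$ is convex. It contains $0$, since $G_0=C-|z|^2-|w|^2$ is positive on $b\Omega$ for large $C$ and $\cL_0G_0=-|L|^2$ on $K$. Thus
\[
 I=(-k_-,k_+),\qquad 0<k_\pm\le\infty.
\]
Convexity of $\cR$ also shows that $\kappa\in\overline I$ if $\cL_\kappa\phi\le0$ on $K$ for some $\phi>0$. The following is the characterization of \cite{Liu,Yum2,AY}; we include a proof in our notation.

\begin{lem}\label{index}
We have $\DF(\Omega)=k_+/(k_++1)$. Moreover $S(\Omega)=k_-/(k_--1)$ if $k_->1$, and $S(\Omega)=\infty$ otherwise. Both quotients are read as $1$ at infinity.
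\end{lem}
\begin{proof}
We work on the side $\rho<0$ if $0<\tau<1$, and on the side $\rho>0$ if $\tau>1$. Put $t=\rho/(\tau-1)>0$ and $\kappa=\tau/(1-\tau)$. In the frame $L,N$, the complex Hessian of $\operatorname{sgn}(\rho)|\rho|^\tau$ is a positive multiple of
\[
 \begin{pmatrix}\lambda&a\\ \bar a&t^{-1}+H_\rho(N,N)\end{pmatrix}.
\]
On the normal line through $p\in b\Omega$, the determinant divided by the last entry is
\[
 \lambda(p)+t\left[(\tau-1)\re N\lambda-|a|^2\right](p)+O(t^2).
\]
By Lemma \ref{closed}, the bracket equals $-\tau^{-1}(1-\tau)^2\cR(\kappa a)$ on $K$. So plurisubharmonicity near $b\Omega$ implies $\cR(\kappa a)\le0$ on $K$, and hence $\kappa\in\overline I$. Conversely, if $\kappa\in I$, then by \eqref{change} we may choose $\rho$ with $\cR(\kappa a)<0$ on $K$. The Hessian is then positive near $b\Omega$, as $\lambda(p)>0$ off $K$. For $\tau<1$ we pass to all of $\Omega$ by composing with a convex nondecreasing function that is the identity near $0$ and constant on $(-\infty,-\eps]$.
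\end{proof}

Sobolev estimates will depend on the length of $I$, through the next lemma.

\begin{lem}\label{gauge}
If $0<s<(k_++k_-)/2$, there are a defining function $\rho$, a smooth function $\beta$, and constants $c_0,C_0>0$ such that, near $b\Omega$,
\begin{equation}\label{riccati}
 \cR(\beta)+s^2|a|^2\le-c_0+C_0(\lambda^2+\rho^2).
\end{equation}
\end{lem}
\begin{proof}
Choose $\kappa_\pm\in I$ with $\kappa_+-\kappa_-=2s$, and $\beta_\pm=\kappa_\pm a+Lg_\pm$ with $\cR(\beta_\pm)<0$ on $K$. With $h=(g_+-g_-)/2s$, the parallelogram law gives
\[
 \cR\Big(\frac{\beta_++\beta_-}2\Big)+s^2|a+Lh|^2=\frac{\cR(\beta_+)+\cR(\beta_-)}2<0\quad\text{on }K.
\]
Replace $\rho$ by $e^h\rho$, and use \eqref{change} and compactness.
\end{proof}

\section{Proof of Main Result}

In this section $\Omega$ is Hartogs, $\rho$ is rotation invariant, and $x=\log|z|^2$.

\subsection{Upper bound for the Diederich-Forn{\ae}ss Index}

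The necessity in the next lemma is the obstruction found in \cite{DFa} and \cite{AH}.

\begin{lem}\label{annulus}
Let $M=\{x_0\le x\le x_1,\ w=w_0\}\subset b\Omega$. Then $\theta=\arg(-\rho_{\bar w})$ is affine in $x$ on $M$. There is a smooth $\phi>0$ with $\cL_\kappa\phi<0$ on $M$ if and only if $|\kappa|\Theta(M)<\pi$.
\end{lem}
\begin{proof}
On $M\subset K$ we have $L=\rho_w\partial_z$. Writing $-\rho_{\bar w}=e^{p(x)+i\theta(x)}$, we get
\[
 a=\frac{\rho_w}z(p'+i\theta'),\qquad D\Big(\frac{\rho_w}z\,b(x)\Big)=\Big|\frac{\rho_w}z\Big|^2b'(x).
\]
Since $Da$ is real, $\theta'$ is a constant $c$. As $\cL_\kappa$ is linear and commutes with rotations, we may average and assume that $\phi=e^{-\kappa p}v(x)$ on $M$. Then
\[
 \cL_\kappa\phi=e^{-\kappa p}|\rho_w/z|^2(v''+\kappa^2c^2v).
\]
If this is negative, multiply $v''+\kappa^2c^2v$ by $\sin\frac{\pi(x-x_0)}{x_1-x_0}$ and integrate by parts to obtain $|\kappa c|(x_1-x_0)<\pi$. Conversely, under this inequality take $v=\cos\big(\gamma(x-\frac{x_0+x_1}2)\big)$ with $|\kappa c|<\gamma<\pi/(x_1-x_0)$.
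\end{proof}

\subsection{Lower bound for the Diederich-Forn{\ae}ss Index}

The function $f=z\rho_z=\bar z\rho_{\bar z}$ is real. Let $Z=K\cap\{f=0\}$. By symmetry $\rho_z=0$ when $z=0$, so $\rho_z=0$ on all of $Z$. We first solve our inequality on $Z$, and then extend the solution to $K$.

\begin{lem}\label{onZ}
If $|\kappa|\Theta(M)<\pi$ for every annulus $M\subset b\Omega$, then there is a smooth $\phi>0$ with $\cL_\kappa\phi<0$ on $Z$.
\end{lem}
\begin{proof}
On $Z$ we have $L=\rho_w\partial_z$, so by \eqref{onK}, $\cL_\kappa$ involves no $w$-derivatives there. Fix $w_0$. Each component of the compact slice $Z\cap\{w=w_0\}$ is the point $z=0$, a circle $|z|^2=A$, an annulus, or a disk. On each one there is a positive solution depending only on $z$. In the first two cases take $e^{-C|z|^2}$ or $e^{-C(|z|^2-A)^2}$ with $C$ large. For an annulus use Lemma \ref{annulus}. On a disk, continuity of the normal at $z=0$ forces $c=0$, so $a=L\log|\rho_w|$, and $|\rho_w(z,w_0)|^{-\kappa}(C-|z|^2)$ is a solution.

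A component of a compact set has arbitrarily small neighborhoods that are relatively open and closed, and the strict inequality persists on such a neighborhood. The slice is therefore a finite disjoint union of compact sets that each carry a solution. These combine into a smooth $\phi_{w_0}(z)>0$ on $\C$ that is a solution on the whole slice. By compactness it is a solution on the part of $Z$ above a neighborhood of $w_0$. For a finite partition of unity $\chi_j(w)$ subordinate to these neighborhoods, $\phi=\sum\chi_j(w)\phi_{w_j}(z)$ satisfies $\cL_\kappa\phi=\sum\chi_j\cL_\kappa\phi_{w_j}<0$ on $Z$.
\end{proof}

On $K\setminus Z$ the rotation field is transverse to the complex tangent space, a fact also exploited in \cite{BS92} and \cite{AH}. We use it in the following form. Write $z\partial_z=fN+qL$ with $q$ smooth. Then
\begin{equation}\label{Lf}
 Lf=H_\rho(L,z\partial_z)=fa+\bar q\lambda.
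\end{equation}
Since $\lambda=\bar L\lambda=0$ on $K$, it follows for real $G$ that
\begin{equation}\label{conj}
 \cL_\kappa(|f|^{-\kappa}G)=|f|^{-\kappa}\cL_0G\quad\text{on }K\setminus Z.
\end{equation}

\begin{lem}\label{patch}
Suppose that $\phi>0$ is smooth and $\cL_\kappa\phi<0$ on $Z$. If $\kappa>0$ then $\kappa\in\overline I$, and if $\kappa<0$ then $\kappa\in I$.
\end{lem}
\begin{proof}
Let $\kappa>0$ and $G=|f|^\kappa\phi$. By compactness and \eqref{conj}, there is $\eps>0$ with $\cL_0G<0$ on $K\cap\{0<G\le\eps\}$. Let $\chi$ be smooth, concave, and nondecreasing, equal to the identity near $0$ and constant on $[\eps,\infty)$. The function $\tilde\phi=|f|^{-\kappa}\chi(G)$ agrees with $\phi$ near $\{f=0\}$, so it is smooth and positive. On $K\setminus Z$,
\[
 \cL_\kappa\tilde\phi=|f|^{-\kappa}\left(\chi'(G)\cL_0G+\chi''(G)|LG|^2\right)\le0.
\]
Hence $\kappa\in\overline I$.

Let $\kappa<0$. By compactness we may fix $C>0$ with $\cL_\kappa\phi-C|f|^{|\kappa|}|L|^2<0$ on $K$. Now let $\chi\ge0$ be smooth, equal to $0$ near $0$ and to $1$ outside $[-1,1]$, and set
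\[
 \tilde\phi=\phi+C|f|^{|\kappa|}\chi(f/\eps)G_0.
\]
By \eqref{Lf}, $Lf$ and $\bar LLf$ are $O(|f|)$ on $K$. So $\cL_0(\chi(f/\eps)G_0)$ is bounded on $K$ uniformly in $\eps$, and it equals $-|L|^2$ where $|f|>\eps$. By \eqref{conj},
\[
 \cL_\kappa\tilde\phi=\cL_\kappa\phi-C|f|^{|\kappa|}|L|^2+O(\eps^{|\kappa|})\quad\text{on }K,
\]
which is negative for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $J=\{\kappa:|\kappa|\Theta(M)<\pi\text{ for all }M\}$. The three lemmas give $I\subset J\subset\overline I$. Therefore $\Theta<\infty$ and
\begin{equation}\label{kpm}
 k_+=k_-=\pi/\Theta,
\end{equation}
and Lemma \ref{index} gives both formulas. If $\Theta>0$ were not attained, then $-\pi/\Theta$ would lie in $J$, and hence in $I$ by Lemmas \ref{onZ} and \ref{patch}. This contradicts \eqref{kpm}.
\end{proof}

\section{Regularity of the Bergman Projection}

\subsection{Estimates below the threshold}

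No symmetry is assumed in this subsection.

\begin{thm}\label{positive}
$P$ is bounded on $W^s(\Omega)$ for $0\le s<(k_++k_-)/2$.
\end{thm}

The framework, in which $\dbar$ and $\dbar^*$ are commuted with an operator adapted to a defining function, comes from \cite{BS91} and \cite{Koh}. The complex correction in the normal direction is as in \cite{LS}. The sharp constant comes from Lemma \ref{gauge} and the Hardy inequality \eqref{hardy}.

Fix $s>0$ in this range, and take $\rho$ and $\beta$ from Lemma \ref{gauge}. Consider smooth $(0,1)$-forms $v=v_1d\bar z+v_2d\bar w$ supported in a thin collar of $b\Omega$, and write $(v_1,v_2)=v_LL+v_NN$. Such a form is in the domain of $\dbar^*$ when $v_N=0$ on $b\Omega$, and then
\begin{equation}\label{system}
\begin{aligned}
 \dbar^*v&=-Lv_L-Nv_N-(\operatorname{div}N)v_N,\\
 |L|^{-2}\dbar v&=\left(-\bar Nv_L+|L|^{-4}\bar Lv_N+\text{terms of order }0\right)d\bar z\wedge d\bar w.
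\end{aligned}
\end{equation}
Put $Q(v)=\|\dbar v\|^2+\|\dbar^*v\|^2$.

\begin{lem}
For such $v$ in the domain of $\dbar^*$,
\begin{gather}
 \|v\|+\|Lv_L\|+\|\bar Lv_L\|+\|\bar Nv_L\|+\|v_N\|_1+\|\rho v\|_1+\|\lambda v\|_{1/2}\le CQ(v)^{1/2},\label{basic}\\
 -\int_\Omega\cR(\beta)|v_L|^2\le Q(v)+CQ(v)^{1/2}\|v_N\|.\label{hardy}
\end{gather}
\end{lem}
\begin{proof}
We use the standard estimate $\|v\|^2\le CQ(v)$ and the Morrey-Kohn identity
\[
 Q(v)=\sum_{j,k}\Big\|\frac{\partial v_j}{\partial\bar z_k}\Big\|^2+\int_{b\Omega}\lambda|v_L|^2\frac{d\sigma}{|\nabla\rho|}
\]
(see \cite[Chapter 2]{Str}). These bound the barred derivatives. Since $\Delta v_j$ is a combination of first derivatives of $\dbar v$ and $\dbar^*v$, we have $\|\Delta(hv_j)\|_{-1}\le CQ(v)^{1/2}$ for any fixed smooth $h$. Now $v_N$ and $\rho v$ vanish on $b\Omega$, and the boundary integral bounds $\lambda v$ in $L^2(b\Omega)$. So the estimates for the Dirichlet problem bound the last three terms of \eqref{basic}, and then \eqref{system} bounds $Lv_L$.

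Next, with $\psi=v_L$, integration by parts gives
\[
 -\int_\Omega\overline{D\beta}\,|\psi|^2=\int_\Omega\bar\beta(L+a)|\psi|^2=(L\psi,\beta\psi)+(\bar\beta\psi,(\bar L+\bar a)\psi).
\]
Each term on the right has modulus at most $Q(v)^{1/2}(\|\beta\psi\|+C\|v_N\|)$. For the first, substitute for $L\psi$ from \eqref{system}, integrate $Nv_N$ by parts, and use the bound on $\bar N\psi$. For the second, \eqref{frame} shows that $(\bar L+\bar a)\psi$ differs by $O(|v_N|)$ from $(\nabla_{\bar L}v)_L$, and $|(\nabla_{\bar L}v)_L|^2\le\sum|\partial v_j/\partial\bar z_k|^2$. Since $2Q^{1/2}\|\beta\psi\|\le Q+\|\beta\psi\|^2$, we obtain \eqref{hardy}.
\end{proof}

The flow of $\re N$ identifies the collar with $b\Omega\times(-\delta_0,0]$, so that $N=\partial_\rho+iT$ with $T=\im N$ tangential. A tangential operator is a smooth family, parametrized by $\rho$, of classical pseudodifferential operators on $b\Omega$. It acts on forms through $v_L$ and $v_N$, and so preserves the domain of $\dbar^*$. Set $\tn h_r^2=\int\|h(\cdot,\rho)\|_{W^r(b\Omega)}^2\,d\rho$.

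For a covector $\xi\neq0$ on $b\Omega$, let $\ell=\xi(L)$ and $t=\xi(T)$, and put $\Sigma=\{\rho=0,\ \ell=0\}$. Modulo $L$ and $\bar L$, we have $[L,T]\equiv-aT$ by \eqref{frame}, and $[\bar N,T]\equiv bT$ for some smooth $b$. Let $A$ be a tangential operator with principal symbol $e^{-sb\rho}(t^2+|\ell|^2)^{s/2}$. Commutation with $X=L$ or $X=\bar N$ acts on principal symbols as the derivation that extends $X$ and sends $\xi(Y)$ to $\xi([X,Y])$. Hence
\begin{equation}\label{symbols}
 [L,A]+saA,\qquad [L,A^*]+A^*sa,\qquad [\bar N,A]
\end{equation}
are tangential operators of order $s$ whose principal symbols vanish on $\Sigma$.

\begin{proof}[Proof of Theorem \ref{positive}]
Let $\varphi\in C^\infty(\overline\Omega)$, and let $u^0=\Box^{-1}\dbar\varphi$, where $\Box^{-1}$ is the $\dbar$-Neumann operator. Then $\dbar u^0=0$, $\dbar^*u^0=\varphi-P\varphi$, and $\|u^0\|\le C\|\varphi\|$. Assume for now that $u^0$ is smooth on $\overline\Omega$. Let $\chi(\rho)$ be a cutoff supported in the collar and equal to one near $b\Omega$, and set $u=\chi u^0$ and $g=\chi P\varphi$. Interior elliptic regularity gives
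\begin{equation}\label{interior}
 \|\dbar u\|_s+\|\dbar^*u+g\|_s+\|\dbar g\|_s\le C\|\varphi\|_s.
\end{equation}
Let $E=\tn u_s+\tn g_s+\|\varphi\|_s$. Call a quantity \emph{negligible} if for every $\eps>0$ it is at most $\eps E+C_\eps\|\varphi\|_s$, with $C_\eps$ independent of $\varphi$. We write $\mathcal N$ for any such quantity.

The coefficients of $\partial_\rho$ in \eqref{system} are constant, so the commutators of these two operators with $A$ are tangential of order $s$. Thus $v=Au$ satisfies $Q(v)^{1/2}\le CE$. As $A$ is elliptic, \eqref{basic} yields
\[
 \tn{Lu_L}_s+\tn{\bar Lu_L}_s+\tn{u_N}_{s+1}+\tn{\rho u}_{s+1}+\tn{\lambda u}_{s+1/2}\le CE.
\]
Interpolating with $\|u\|+\|g\|\le C\|\varphi\|$, we see that
\[
 \tn{Lu_L}_{s-1},\ \tn{\bar Lu_L}_{s-1},\ \tn{u_N}_s,\ \tn{\rho u}_s,\ \tn{\lambda u}_s,\ \tn u_{s-1},\ \tn g_{s-1}
\]
are negligible. A principal symbol of order $s$ that vanishes on $\Sigma$ can be written $b_0\rho+b_1\ell+b_2\bar\ell$, with $b_0$ of order $s$ and $b_1,b_2$ of order $s-1$. So $\|Bu_L\|$ is negligible for every tangential $B$ with such a symbol.

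Put $\psi=v_L$. From \eqref{system}, \eqref{symbols}, and \eqref{interior} we now get
\begin{equation}\label{first}
 \|\dbar v\|+\|\dbar^*v-sa\psi+Ag\|\le\mathcal N,
\end{equation}
and in the same way
\[
 \tn{\dbar^*A^*v-A^*(\dbar^*v+sa\psi)}_{-s}\le\mathcal N.
\]
Since $|(g,\dbar^*A^*v)|=|(\dbar g,A^*v)|\le C\|\varphi\|_sE$, it follows that
\[
 |(Ag,\dbar^*v+sa\psi)|\le E\mathcal N.
\]
Substitute for $Ag$ from \eqref{first} and take real parts. The cross terms cancel, leaving
\begin{equation}\label{upperQ}
 Q(v)\le s^2\|a\psi\|^2+E\mathcal N.
\end{equation}
On the other hand, \eqref{hardy} and \eqref{riccati} give
\[
 s^2\|a\psi\|^2+c_0\|\psi\|^2\le Q(v)+E\mathcal N.
\]
Thus $\|\psi\|^2\le E\mathcal N$, so $\|\psi\|$ is negligible. By \eqref{upperQ} and \eqref{first}, so is $\|Ag\|$. By ellipticity $E$ itself is negligible, which means that $E\le C\|\varphi\|_s$. Finally, $P\varphi$ is harmonic and $\partial_\rho g=iTg+\chi'P\varphi$, so the Poisson and trace estimates give
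\[
 \|P\varphi\|_s\le C\|g\|_{W^{s-1/2}(b\Omega)}\le C(\tn g_s+\tn{\partial_\rho g}_{s-1})\le C\|\varphi\|_s.
\]

It remains to remove the smoothness assumption. By \cite{DFb}, we can write $\rho=e^hr$ with $-(-r)^\tau$ strictly plurisubharmonic for some $\tau>0$. For small $\eta>0$, the domain $\Omega_\eta=\{\rho+\eta e^h<0\}$ is strictly pseudoconvex, so its $\dbar$-Neumann operator preserves smoothness up to the boundary by Kohn's theorem (see \cite{Str}). All of the constructions above can be made to depend smoothly on $\eta\in[0,\eta_0]$, and \eqref{riccati} persists with $c_0/2$ in place of $c_0$. So the Bergman Projections $P_\eta$ satisfy $\|P_\eta\varphi\|_{W^s(\Omega_\eta)}\le C\|\varphi\|_s$ with $C$ independent of $\eta$. As $\eta\to0$, $P_\eta\varphi\to P\varphi$ locally uniformly, and Fatou's lemma gives $\|P\varphi\|_s\le C\|\varphi\|_s$. The theorem follows by density.
\end{proof}

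\subsection{Failure at and above the threshold}

Let $\Omega$ be Hartogs with $\Theta>0$, and put $\nu=\pi/\Theta$. Choose $M=\{x_0\le x\le x_1,\ w=w_0\}$ with $\Theta(M)=\Theta$. Then $M$ lies in no larger annulus in $b\Omega$. After a translation and rotation in $w$, we have $w_0=0$ and $\theta=c(x-x_*)$ on $M$, where $x_*$ is the midpoint. Extending $\theta$ as $\arg(-\rho_{\bar w}(x,0))$, we have near $M$
\begin{equation}\label{taylor}
 \rho(x,w)=\rho(x,0)-2|\rho_w(x,0)|\re(we^{-i\theta(x)})+O(|w|^2).
\end{equation}
We will dilate $w$ and pass to the model studied by Kiselman \cite{Kis} and Barrett \cite{Bar}. As in \cite{Chr}, the other ingredient is an a priori estimate off a discrete set of exponents, although ours is in weighted norms.

\begin{lem}\label{end}
For small $d>0$, and then small $r_0>0$, the set
\[
 U=\Omega\cap\{x_0-d<x<x_1+d,\ |w|<r_0\}
\]
is a union of components of $\Omega\cap\{|w|<r_0\}$. It carries a holomorphic branch $\zeta=\xi+iy$ of $\log w$ with $y$ bounded. The set $U_\zeta$ of values of $x$ above each $\zeta$ is an interval. As $\xi\to-\infty$, uniformly in $y$,
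\[
 m(\zeta):=\pi\int_{U_\zeta}e^xdx\longrightarrow m_0(y):=\pi\int_{\{x_0<x<x_1,\ |y-\theta(x)|<\pi/2\}}e^xdx.
\]
\end{lem}
\begin{proof}
Near $M$ we have $\lambda\ge-C|\rho|$, and so $\rho_{xx}\ge-C(|\rho|+|\rho_x|)$. For fixed $w$, this reads $\rho_{xx}+b_1\rho_x+b_2\rho\ge0$ with measurable $|b_j|\le C$. A solution of the homogeneous equation with initial value $0$ and slope $1$ has positive derivative on an interval of some fixed length $d$. Variation of constants therefore gives
\begin{equation}\label{monotone}
 \rho(x',w)=0\le\rho_x(x',w)\quad\Longrightarrow\quad\rho_x(\cdot,w)\ge0\text{ on }[x',x'+d].
\end{equation}
By maximality of $M$, it follows that $\rho(x,0)>0$ on $(x_1,x_1+d]$, and likewise on $[x_0-d,x_0)$. This proves the first claim. By \eqref{taylor}, on $U$ we have $w\ne0$, $\rho(x,0)\le C|w|$, and $\cos(\arg w-\theta(x))\ge-C|w|$. So the condition $|y-\theta(x)|<\pi$ defines a branch of $\log w$. Moreover, for any $\eps>0$ and all sufficiently negative $\xi$, $U_\zeta$ lies between the two intervals
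\[
 \{x:\ x_0\mp\eps<x<x_1\pm\eps,\ |y-c(x-x_*)|<\pi/2\pm\eps\}.
\]
This gives the limit, and shows that any gap in $U_\zeta$ has length $O(\eps)$. By \eqref{monotone} a gap has length at least $d$, so there are none when $r_0$ is small.
\end{proof}

The function $m_0$ is positive exactly when $|y|<y_0:=(\pi+\Theta)/2$. Integrating first in $y$, we find
\[
 \hat m(\mu):=\int m_0(y)e^{2i\mu y}dy=\frac{\pi e^{x_*}}{|c|}\cdot\frac{\sin\pi\mu}\mu\cdot\frac{\sin\big(\Theta(\mu-\frac i{2c})\big)}{\mu-\frac i{2c}}.
\]
The zeros of $\hat m$ are $j$ and $j\nu+\frac i{2c}$ for integers $j\ne0$. Put $\mu_1=\nu+\frac i{2c}$ and $\Gamma(\xi)=\int m_0(y)e^{-(\xi-2iy)^2}dy$, so that
\begin{equation}\label{Gamma}
 \int_\R\Gamma(\xi)e^{\mu\xi}d\xi=\sqrt\pi\,e^{\mu^2/4}\,\hat m(\mu).
\end{equation}

By a test function we will mean a rotation invariant $\varphi\in C_c^\infty(U)$. Then $g=P\varphi$ is rotation invariant, so $g_z=0$. By Lemma \ref{end}, $wg=F(\zeta)$ on $U$ for a holomorphic function $F$, and $|g|^2dV$ pushes forward to $|F|^2m\,d\xi\,dy$. Let $U_0=U\cap\{|w|>r_0/2\}$. For every holomorphic $h\in L^2(U)$,
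\begin{equation}\label{orth}
 |(g-\varphi,h)_U|\le C\|\varphi\|\,\|h\|_{U_0}.
\end{equation}
Indeed, let $\chi(w)$ be a cutoff supported in $|w|<r_0$ and equal to one for $|w|\le r_0/2$. Extend $\chi h$ by zero to $\Omega$, and solve $\dbar u=\dbar(\chi h)$ with $\|u\|\le C\|h\|_{U_0}$. Then $g-\varphi$ is orthogonal to $\chi h-u$, which gives \eqref{orth}.

Fix $\gamma>0$ outside $\mathbb Z\cup\nu\mathbb Z$, and for $b\in\R$ let $\omega_b(\xi)=(\cosh(\xi-b))^{-\gamma-1}$. We first show that $g$ cannot concentrate at the edges $y=\pm y_0$.

\begin{lem}\label{edges}
There is a half-strip $\Pi=\{\xi<\xi_1,\ |y|<y_0-\eps\}$, with closure in $\zeta(U)$, such that for all $b$ and all test functions,
\[
 \|\omega_bg\|_U\le C\left(\|\omega_bF\|_{L^2(\Pi)}+\|\omega_b\varphi\|+\omega_b(0)\|\varphi\|\right).
\]
Any sufficiently negative $\xi_1$ may be used.
\end{lem}
\begin{proof}
The first two derivatives of $\log\omega_b$ are bounded by $\gamma+1$. So we can choose $\psi(y)$, bounded on $U$ independently of $\eps$, such that $\Phi=2\log\omega_b+\psi$ satisfies $\Delta_\zeta\Phi\ge1$ everywhere and $\Delta_\zeta\Phi\ge1/\eps$ where $||y|-y_0|\le\eps$. Let $U'$ be the part of $U$ where $||y|-y_0|>\eps$.

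The set $U$ is pseudoconvex. By H\"ormander's theorem \cite{Hor}, a closed form $\alpha\,d\bar\zeta$ on $U$ equals $\dbar u$ for some $u$ with $\int|u|^2e^{-\Phi}\le C\int|\alpha|^2e^{-\Phi}/\Delta_\zeta\Phi$. (To apply the strictly plurisubharmonic version, add a small multiple of $|z|^2+|w|^2$ to $\Phi$ and pass to the limit.) For the form $\dbar(\omega_b^2g)=\omega_b\omega_b'g\,d\bar\zeta$, we get
\[
 \|u/\omega_b\|_U^2\le C\|\omega_bg\|_{U'}^2+C\eps\|\omega_bg\|_U^2,
\]
with $C$ independent of $\eps$ and $b$. The function $h=\omega_b^2g-u$ is holomorphic, and $\|h/\omega_b\|_U\le C\|\omega_bg\|_U$. By \eqref{orth},
\[
 \|\omega_bg\|_U^2=(g,h)_U+(g,u)_U\le C\|\omega_bg\|_U\left(\|\omega_b\varphi\|+\omega_b(0)\|\varphi\|+\|u/\omega_b\|_U\right).
\]
Fix $\eps$ small enough to absorb the term containing it. For sufficiently negative $\xi_1$, the set $U'\cap\{\xi<\xi_1\}$ lies above $\Pi$, and the rest of $U'$ contributes at most $C\omega_b(0)\|\varphi\|$.
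\end{proof}

\begin{lem}\label{limit}
Let $b_j\to-\infty$, and let $\varphi_j$ be test functions with $\|\varphi_j\|\le Ce^{-\gamma b_j}$ and $\|\omega_{b_j}P\varphi_j\|_U\le C$. Along a subsequence, $F_j(\zeta+b_j)$ converges locally uniformly on $|y|<y_0$ to a function $F_\infty$, and for every $t\in\R$,
\begin{equation}\label{conv}
 \int_\R F_\infty(\xi)\Gamma(\xi-t)\,d\xi=\lim_j(\varphi_j,h_j)_U,\qquad h_j=w^{-1}e^{-(\zeta-b_j-t)^2}.
\end{equation}
\end{lem}
\begin{proof}
The integrals $\int|F_j(\zeta+b_j)|^2\omega_0^2\,m(\zeta+b_j)\,d\xi\,dy$ are bounded. So a subsequence converges, and $F_\infty$ grows at most exponentially on closed substrips. With the Cauchy-Schwarz inequality, the same bound lets us pass to the limit under the integral sign:
\[
 (P\varphi_j,h_j)_U\to\iint F_\infty(\zeta)\,e^{-(\zeta-2iy-t)^2}m_0(y)\,d\xi\,dy.
\]
For each $y$, Cauchy's theorem moves the $\xi$-integral to the real axis, which produces the left side of \eqref{conv}. Since $\|h_j\|_{U_0}\le Ce^{-b_j^2/2}$, \eqref{orth} completes the proof.
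\end{proof}

\begin{lem}\label{apriori}
There is a constant $C$ such that $\sup_\Pi e^{-\gamma\xi}|F|\le C\|e^{-\gamma\xi}\varphi\|$ for every test function for which the left side is finite.
\end{lem}
\begin{proof}
Otherwise there are $\varphi_j$ with $\sup_\Pi e^{-\gamma\xi}|F_j|=1$ and $\|e^{-\gamma\xi}\varphi_j\|\to0$. Choose $b_j+iy_j\in\Pi$ at which $e^{-\gamma\xi}|F_j|\ge1/2$. Since $\|P\varphi_j\|\to0$, we have $b_j\to-\infty$. By Lemma \ref{edges}, $\|\omega_{b_j}P\varphi_j\|_U\le Ce^{\gamma b_j}$, so Lemma \ref{limit} applies to $e^{-\gamma b_j}\varphi_j$. The limit satisfies $F_\infty\not\equiv0$ and $|F_\infty(\xi)|\le e^{\gamma\xi}$. The right side of \eqref{conv} vanishes, because $\|e^{\gamma\xi}h_j\|_U\le Ce^{\gamma b_j}$.

Thus the bounded function $e^{-\gamma\xi}F_\infty$ annihilates every translate of $e^{\gamma\xi}\Gamma\in L^1(\R)$. By \eqref{Gamma} and the choice of $\gamma$, the Fourier transform of $e^{\gamma\xi}\Gamma$ has no real zeros. By Wiener's Tauberian theorem its translates span a dense subspace of $L^1(\R)$. So $F_\infty\equiv0$, a contradiction.
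\end{proof}

\begin{proof}[Proof of Theorem \ref{sobolev}]
Boundedness for $s<\pi/\Theta$ follows from Theorem \ref{positive} and \eqref{kpm}. It remains to treat $\Theta>0$ and $s\ge\nu$.

For $r\geq0$ let $n=\lfloor r\rfloor$ and $q(\mu)=(\mu-1)\cdots(\mu-n-1)$, so that $w^{n+2}\partial_w^{n+1}g=q(\partial_\zeta)F$. A harmonic $g\in W^r(\Omega)$ satisfies $\|\delta^{n+1-r}\nabla^{n+1}g\|\le C\|g\|_r$, where $\delta$ is the distance to $b\Omega$ \cite[Theorem 4.2]{JK}. Let $\Pi'=\{\xi<\xi_1+1,\ |y|<y_0-\eps/2\}$. By \eqref{taylor}, if $\xi_1$ is sufficiently negative, each $U_\zeta$ with $\zeta\in\Pi'$ contains an interval of fixed length on which $\delta\ge|w|/C$. Hence
\begin{equation}\label{weighted}
 \|e^{-r\xi}q(\partial_\zeta)F\|_{L^2(\Pi')}\le C\|g\|_r.
\end{equation}

For very negative $b$, define the test function $\varphi^b=w^{-1}\chi_1(x-x_*)\chi_2(\zeta-b)$. Here $\chi_1$ and $\chi_2$ are bump functions with small support, $\chi_2$ is radial, and they are normalized so that $(\varphi^b,w^{-1}G(\zeta))_U=\overline{G(b)}$ for entire $G$. By scaling in $w$, $\|\varphi^b\|_r\le Ce^{-rb}$.

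Let $p=\pi|c|$ and $b_j\to-\infty$, and consider $\varphi_j=\sum_{l=0}^nc_{j,l}\varphi^{b_j+lp}$ with unit coefficient vectors. These functions are bounded in $L^2$. Along a subsequence $c_{j,l}\to c_l$, and Lemma \ref{limit} gives $F_\infty$ with $\iint|F_\infty|^2m_0<\infty$. In particular, $F_\infty$ and each of its derivatives is bounded on $\R$. Equation \eqref{conv} becomes
\begin{equation}\label{model}
 \int_\R F_\infty(\xi)\Gamma(\xi-t)\,d\xi=\sum_{l=0}^nc_le^{-(lp-t)^2}.
\end{equation}

Suppose first that $P$ is bounded on $W^\nu$. Take $r=\nu$ and $\varphi_j=\varphi^{b_j}$. By \eqref{weighted}, Fatou's lemma, and the mean value inequality, $G=q(\partial_\zeta)F_\infty$ satisfies $e^{-\nu\xi}G\in L^2(\R)$. Apply $q(\partial_t)$ to \eqref{model}, integrate against $e^{-\mu t}$, and use \eqref{Gamma} to get
\[
 \hat m(\mu)\int_\R G(\xi)e^{-\mu\xi}d\xi=q(\mu),\qquad 0<\re\mu<\nu.
\]
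At $\mu=\mu_1-\eta$ with $\eta\downarrow0$, the integral is $O(\eta^{-1/2})$ and $\hat m(\mu)=O(\eta)$. So $q(\mu_1)=0$, which is false because $\mu_1$ is not real.

Suppose next that $s>\nu$ and $P(C_c^\infty(\Omega))\subset W^s(\Omega)$. Choose $\gamma$ above in $(\nu,s)$, and take $r=\gamma$. For any test function, \eqref{weighted} and the mean value inequality give $\partial_w^{n+1}g=O(|w|^{\gamma-n-2})$ above $\Pi$. Since $n<\gamma<n+1$, integrating $n+1$ times shows that above $\Pi$, $g$ is the sum of a unique polynomial in $w$ of degree less than $n$ and a term that is $O(|w|^{\gamma-1})$.

The vanishing of this polynomial imposes $n$ linear conditions on $\varphi$. So we can choose the unit vectors $(c_{j,0},\dots,c_{j,n})$ to make it vanish for each $\varphi_j$. Lemma \ref{apriori} then gives $|F_j|\le Ce^{\gamma(\xi-b_j)}$ on $\Pi$, so $|F_\infty(\xi)|\le Ce^{\gamma\xi}$. From \eqref{model},
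\[
 \hat m(\mu)\int_\R F_\infty(\xi)e^{-\mu\xi}d\xi=\sum_{l=0}^nc_le^{-lp\mu},\qquad0<\re\mu<\gamma.
\]
Thus the nonzero polynomial $\sum_{l=0}^nc_lX^l$ vanishes at $e^{-p},\dots,e^{-np}$ and at the non-real number $e^{-p\mu_1}$. These are $n+1$ distinct points, a contradiction.
\end{proof}

\section{Nonexistence of a Family of Good Vector Fields}\label{sec:good}

In the sense of \cite{BS99}, which is the one used in \cite{AH}, a family of good vector fields consists of $(1,0)$-fields $X_\eps$, $\eps>0$, each smooth near the points of infinite type and satisfying there
\[
 C^{-1}<|X_\eps\rho|<C,\qquad|\arg X_\eps\rho|<\eps,\qquad|\partial\rho([X_\eps,\partial_{\bar z_j}])|<\eps\quad(j=1,2),
\]
with $C$ independent of $\eps$.

\begin{proof}[Proof of Theorem \ref{good}]
On the punctured unit disk write $w=\exp(-e^{-u}+it)$. Let $b\ge0$ be smooth, $2\pi$-periodic, not identically zero, and zero on an open interval $J$. Let $\chi\ge0$ be smooth, with $\chi(u)=0$ for $u\le1$ and $\chi(u)=1$ for $u\ge2$. Put $q=\chi(u)b(u+t)/u$, and define $\psi_0$ by
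\[
 \psi_0=0\ \text{ for }u\le1,\qquad \partial_u\psi_0=\int_1^ue^{v-u}q(v,t)\,dv.
\]
As $u\to\infty$, $\partial_u\psi_0\asymp1/u$ and each $\partial_t^j\psi_0$ is $O(\log u)$. Let $\psi_1$ solve $\Delta\psi_1=-|w|^{-2}\partial_t^2\psi_0$ on the disk with zero boundary values. The right side and all its $t$-derivatives lie in $L^p$ for every $p<\infty$, so every $\partial_t^j\psi_1$ is $C^1$ on the closed disk. In particular $\partial_u\partial_t^j\psi_1=O(e^{-u})$. The sum $\psi=\psi_0+\psi_1$ satisfies
\[
 e^{-2u}|w|^2\Delta\psi=\psi_{uu}+\psi_u+e^{-2u}\psi_{tt}=q\ge0.
\]
We have $\psi_u\asymp1/u$ and $\psi\asymp\log u$, and this equation shows inductively that every derivative of $\psi$ in $(u,t)$ is $O(\log u)$.

Let $\Omega=\{|w|<1,\ |z|^2<e^{-\psi(w)}\}$, a bounded pseudoconvex Hartogs domain. For small $z\neq0$, the equation $\psi(u,t)=-\log|z|^2$ determines $u=u(z,t)$. This function is at least a fixed positive power of $1/|z|$, and each of its derivatives is bounded by a power of $u$. Hence $e^{-u(z,t)}$ extends smoothly by zero to $z=0$. Near $z=0$ the boundary is the graph $-\log|w|=e^{-u(z,t)}$, so $b\Omega$ is smooth. Since $\rho_z\ne0$ on $b\Omega\cap\{z\ne0\}$, we have $\Theta=0$ and $\DF(\Omega)=1$.

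On the simply connected spiral strip $\{u>2,\ u+t\in J\}$ we can write $\psi=-2\re h$ with $h$ holomorphic. So $\{z=e^{h(w)}\}$ is a connected complex curve in $b\Omega$. On it $f=z\rho_z$ is positive and has infimum zero. Suppose that good vector fields exist. On the curve,
\[
 \bar L(X_\eps\rho)=H_\rho(X_\eps,L)+\partial\rho(\nabla_{\bar L}X_\eps)=\bar aX_\eps\rho+O(\eps),
\]
while $\bar Lf=\bar af$ by \eqref{Lf}. A weak-$*$ limit $G$ of $X_\eps\rho$ on the curve is therefore real, satisfies $C^{-1}\le G\le C$, and makes $G/f$ holomorphic. So $G/f$ is constant, which contradicts $\inf f=0$.
\end{proof}

\section{Existence of a Stein Neighborhood Basis}

\begin{proof}[Proof of Corollary \ref{stein}]
If $\Theta<\pi$, then $S(\Omega)<\infty$ by Theorem \ref{main}. If $\Theta>\pi$, we argue as in \cite{DFa}. In \eqref{taylor}, choose $x'<x_*<x''$ in $[x_0,x_1]$ at which $\pi/2<|\theta|<\pi$. There is $t_0>0$ such that, for $0<t\le t_0$, the point $(z,-t)$ is in $\Omega$ when $x=x'$ or $x=x''$, and is outside $\overline\Omega$ when $x=x_*$. By the continuity principle, every pseudoconvex neighborhood of $\overline\Omega$ contains the annuli $\{x'\le x\le x'',\ w=-t\}$ for $0\le t\le t_0$. It thus contains a fixed point outside $\overline\Omega$.
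\end{proof}

Without symmetry, the following takes the place of \eqref{kpm}. The proof uses the elliptic regularization of Kohn and Nirenberg \cite{KN}.

\begin{thm}\label{compare}
If $k_++k_->1/2$, then $k_-\le k_+\le k_-+1$.
\end{thm}
\begin{proof}
It suffices to show that $[\frac12-s,s)\subset I$ whenever $\frac14<s<(k_++k_-)/2$. For then $k_+\ge s$ and $k_-\ge s-\frac12$, and we let $s$ increase to $(k_++k_-)/2$. So fix $\kappa\in[\frac12-s,s)$, and put $r_0=s+\frac12-\kappa>\frac12$.

Take $\rho$ and $\beta$ from Lemma \ref{gauge}, and set $V=C_0\lambda^2$. We work on $b\Omega$ with the measure $d\sigma/|\nabla\rho|$, for which $L$ is divergence free. For real $\psi$,
\[
 -\int\cR(\beta)\psi^2=2\re\big((L+\tfrac a2)\psi,\beta\psi\big)-\|\beta\psi\|^2\le\|(L+\tfrac a2)\psi\|^2.
\]
For $\alpha\in\R$, integration by parts gives
\begin{align*}
 q_\alpha(\psi):=((V-\cL_\alpha)\psi,\psi)&=(V\psi,\psi)+\re\big((L+\alpha a)\psi,(L+(1-\alpha)a)\psi\big)\\
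 &=(V\psi,\psi)+\|(L+\tfrac a2)\psi\|^2-(\alpha-\tfrac12)^2\|a\psi\|^2.
\end{align*}
Thus $\|L\psi\|^2\le2q_\alpha(\psi)+C_\alpha\|\psi\|^2$ for every $\alpha$, and by \eqref{riccati},
\begin{equation}\label{coercive}
 \|L\psi\|^2+\|\psi\|^2\le Cq_\alpha(\psi)\quad\text{when }|\alpha-\tfrac12|\le s.
\end{equation}

Write $L=X+iY$ with $X,Y$ real. Let $\Lambda=(1+X^*X+Y^*Y+T^*T)^{1/2}$ and $\|\cdot\|_r=\|\Lambda^r\cdot\|$. For $0<\eps<1$, the real elliptic equation
\[
 (V-\cL_\kappa+\eps\Lambda^2)\phi=1
\]
is coercive by \eqref{coercive}. It has a smooth real solution with $\|\phi\|\le C$, where constants are now independent of $\eps$. Testing against the negative part of $\phi$ shows that $\phi\ge0$. At a zero of $\phi$ the left side would be nonpositive, so $\phi>0$. Since $V=0$ on $K$, it remains to show that $F=\eps\Lambda^2\phi$ tends to zero uniformly as $\eps\to0$.

Let $r>0$ and $\psi=\Lambda^r\phi$. As in \eqref{symbols}, $\Lambda^{\pm r}L\Lambda^{\mp r}=L\pm ra+B_\pm$, where $B_\pm$ has order zero and its principal symbol vanishes when $\ell=0$. Hence, for every $\eta>0$,
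\[
 \|B_\pm\psi\|\le C(\|L\psi\|_{-1}+\|\psi\|_{-1})\le\eta(\|L\psi\|+\|\psi\|)+C_\eta\|\phi\|.
\]
The same bound holds for the errors of order $-1$ that come from conjugating $a$ and $V$. Pairing the equation with $\Lambda^{2r}\phi$, we therefore get
\[
 q_{\kappa+r}(\psi)+\eps\|\psi\|_1^2\le\eta(\|L\psi\|^2+\|\psi\|^2)+C_{\eta,r}.
\]
For $r=r_0$, \eqref{coercive} applies and gives $\|\phi\|_{r_0}^2+\eps\|\phi\|_{r_0+1}^2\le C$. For arbitrary $r>0$ we get
\[
 \|L\phi\|_r^2+\eps\|\phi\|_{r+1}^2\le C_r(1+\|\phi\|_r^2).
\]
Taking $r=r_0+1$ and then $r=r_0+2$ shows that $\|F\|_{r_0}+\|LF\|_{r_0}\le C$. Since $\|F\|_{r_0-2}\le C\eps$, interpolation gives $\|F\|_r+\|LF\|_r\to0$ for a fixed $r\in(\frac12,r_0)$.

For $p\in b\Omega$, the map $e(u)=\exp(u_1X+u_2Y)p$ embeds a small disk of $\R^2$ in $b\Omega$. Integrating along its radii, we find
\[
 |F(p)|\le C\int(|F|+|LF|)(e(u))\,\frac{du}{|u|}.
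\]
The trace of $W^r(b\Omega)$ on this disk lies in $W^{r-1/2}$, which embeds in $L^q$ for some $q>2$. By H\"older's inequality, $|F(p)|\le C(\|F\|_r+\|LF\|_r)$ uniformly in $p$. Thus $\cL_\kappa\phi=F-1<0$ on $K$ for small $\eps$, and $\kappa\in I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{index}, $k_+=k$. We always have $(k_++k_-)/2\ge k/2$. The number $k-\frac12$ exceeds $k/2$ only when $k>1$, and then Theorem \ref{compare} gives $(k_++k_-)/2\ge k-\frac12$. So (1) follows from Theorem \ref{positive}.

If $S(\Omega)<\infty$, then $1<k_-\le k$. So $\tau>1/2$ and $S(\Omega)\ge k/(k-1)=\tau/(2\tau-1)$. If $\tau>2/3$, then $k>2$ and $k_-\ge k-1>1$. So $S(\Omega)\le(k-1)/(k-2)=(2\tau-1)/(3\tau-2)$.
\end{proof}

\end{document}
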